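\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\Ztr}{\Z_{tr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\title[One-cycles and semi-topological K-theory]{Lawson homology of one-cycles and semi-topological K-theory of uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the integral cycle map $L_1H_k(X)\to H_k(X)$ is an isomorphism in every degree for every smooth projective rationally connected complex variety. For an arbitrary smooth projective variety, the cone of this map depends only on the maximal rationally connected quotient. We deduce that the semi-topological K-theory of a uniruled fourfold with zero-cycles supported on a surface equals topological K-theory in positive degrees and injects in degree zero. In higher dimensions we reduce the corresponding statement to rational coefficients. The proofs use the insertion of rational curves into families of maps from the sphere, $h$-descent, and the theorem of Graber, Harris and Starr.
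\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective complex variety. Friedlander and Walker \cite{FW1} defined groups $K_i^{sst}(X)$, built from the spaces of algebraic maps from $X$ to Grassmannians, together with comparison maps
$$\kappa_i:K_i^{sst}(X)\to ku^{-i}(X^{an}).$$
Their counterpart for cycles is Lawson homology \cite{L}. It is given by $L_rH_k(X)=\pi_{k-2r}\mathcal Z_r(X)$, where $\mathcal Z_r(X)$ is the topological group of $r$-cycles, and it comes with cycle maps
$$cyc_{r,k}:L_rH_k(X)\to H_k(X,\Z).$$
A spectral sequence of Friedlander, Haesemeyer and Walker \cite{FHW} links the two comparisons.

Voineagu \cite{Vo} proved that all these maps are isomorphisms for a rationally connected threefold. For a fourfold with zero-cycles supported on a surface, he proved that $\kappa_i$ is bijective for $i\ge3$ and injective for $i=2$. With rational coefficients he obtained bijectivity for $i\geq1$ and injectivity for $i=0$. The torsion that separates these two ranges comes from one-cycles. Here we study the cycle map for one-cycles integrally and in all dimensions.

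The second section collects the known results that we use. In the third we describe the cone of $cyc_{1,*}$ as a space of zero-cycles on $X$ over the field $\C(z)$. In the fourth we prove that the space of rational maps from $\PP^1$ to a rationally connected variety is contractible. The fifth section passes from maps to cycles and proves the following theorem.

\begin{theorem}\label{A}
Let $X$ be a smooth projective rationally connected complex variety. Then
$$cyc_{1,k}:L_1H_k(X)\to H_k(X,\Z)$$
is an isomorphism for every $k\ge2$.
\end{theorem}

The sixth section extends this to fibrations, with arbitrary singular fibres.

\begin{theorem}\label{B}
Let $f:X\dashrightarrow B$ be a dominant rational map of smooth projective complex varieties with rationally connected general fibre. Then $f$ induces a quasi-isomorphism between the cones of the cycle maps for one-cycles on $X$ and on $B$. If $f$ is a morphism, there is a long exact sequence
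$$\cdots\to L_1H_k(X)\to L_1H_k(B)\oplus H_k(X)\to H_k(B)\to L_1H_{k-1}(X)\to\cdots.$$
\end{theorem}

One consequence is that $H^d_{nr}(X,\Z/m)=0$ for every uniruled $d$-fold. The last section contains the applications to K-theory.

\begin{theorem}\label{C}
Let $X$ be a smooth projective uniruled variety of dimension $d\ge3$.

a) With coefficients $\Z/m$, the map $\kappa_i$ is bijective for $i\ge d-2$ and injective for $i=d-3$.

b) If $\kappa_i\otimes\Q$ is bijective for $i\ge d-3$ and injective for $i=d-4$, then the same is true of $\kappa_i$.
\end{theorem}

\begin{theorem}\label{Dthm}
Let $X$ be a smooth projective fourfold whose zero-cycles are supported on a closed subset of dimension at most two. If $X$ is uniruled, then
$$K_i^{sst}(X)\simeq ku^{-i}(X^{an})\quad(i\ge1),\qquad K_0^{sst}(X)\hookrightarrow ku^0(X^{an}).$$
Without uniruledness, $\kappa_i$ is bijective for $i\ge2$ and injective for $i=1$, and there are examples for which $\kappa_1$ is not surjective.
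\end{theorem}

For $d\ge5$ we do not prove the rational hypothesis in Theorem \ref{C}(b) for rationally connected varieties in general. It concerns cycles of dimension at least two and is of the same nature as Suslin's conjecture, which implies Grothendieck's standard conjectures \cite{Be}.

Theorem \ref{A} is part of a comparison conjectured by Tian \cite[\S8]{T2}. The best previous results are due to Hu and Wu. They proved the integral Hodge conjecture for one-cycles on rationally connected varieties \cite{HW1}, and then bijectivity of $cyc_{1,2}$ and surjectivity of $cyc_{1,3}$ and $cyc_{1,4}$ \cite{HW2}. For the Griffiths group see also Tian and Xu \cite{TX}. In \cite{HW3} Hu and Wu proved surjectivity in all degrees for rationally connected complete intersections in homogeneous spaces. They also recorded that the methods of \cite{Vo} give bijectivity for $k\ge d$ and injectivity for $k=d-1$. This left surjectivity open for $5\le k<d$, and injectivity open for $3\le k\le d-2$.

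For fibrations, invariance of the cokernel of $cyc_{1,2}$ is proved in \cite{HW1}, using low-degree comparisons of Tian \cite{T1}. The rationally connected case of Theorem \ref{Dthm}, and its range $i\ge2$, can also be deduced from \cite{HW2,HW3}.

Our proofs do not depend on these preprints, but several ideas come from earlier work. Correcting a smooth map to a holomorphic one by inserting many small spheres goes back to the gluing methods of Taubes and Donaldson. It was developed by Gournay \cite{Go} and by Du, Guo and Xie \cite{DGX}, and was used with parameters in \cite{HW2}. Our version allows the given maps to bubble and needs no positivity assumption on them. Contractibility of spaces of rational maps was proved, in homological form, by Gaitsgory \cite{Ga} for targets covered by open subsets of affine space. Our use of discs follows the pattern of nonabelian Poincar\'e duality \cite{Sa}. The functor $\D$ below is a realization of the birational motives of Kahn and Sujatha \cite{KS}. Weil restriction is applied to a related question on zero-cycles by Wu \cite{Wu}.

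\section{Notations and recollection}

Schemes are quasi-projective over $\C$, apart from spectra of fields and local or semilocal rings and their base changes. We write $Sm\subset Sch$ for the subcategory of smooth schemes. Varieties are irreducible. A smooth variety is called rationally connected if a smooth projective compactification of it is. We put $L_1H_k=0$ for $k<2$. For $X$ smooth projective of dimension $d$ and $0\le q\le d$, we identify morphic cohomology $L^qH^n(X)$ with $L_{d-q}H_{2d-n}(X)$ \cite{FL}.

For a presheaf $G$ on $Sch$, let $G(\Delta^n)$ be the filtered colimit of $G(S)$ over all continuous maps from the topological simplex $\Delta^n$ to $S(\C)$. Let $z(X,r)$ be the presheaf of equidimensional relative $r$-cycles on $X$.

\begin{theorem}[Friedlander--Walker \cite{FW2,FW3}]\label{fw}
If $G$ is a presheaf of abelian groups whose $h$-sheafification is zero, then $G(\Delta^\bullet)$ is acyclic. The homology of $z(X,r)(\Delta^\bullet)$ in degree $j$ is $L_rH_{2r+j}(X)$.
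\end{theorem}

Every scheme has an $h$-cover by smooth schemes. So a presheaf $F$ on $Sm$ determines an $h$-sheaf $F_h$ on $Sch$, and we put
$$|F|=F_h(\Delta^\bullet).$$
For a complex in nonnegative homological degrees we take the total complex.

From now on $V$ denotes a valuation ring containing $\C$ whose fraction field $E$ is algebraically closed. The \emph{stalk} $F(V)$ is the colimit of $F(T)$ over the maps $\Spec V\to T$ with $T$ smooth. By resolution of singularities, the smooth varieties dominated by $\Spec E$ are cofinal among all schemes receiving a map from $\Spec V$. These stalks form a conservative family for the $h$-topology \cite{GK}. Theorem \ref{fw} therefore gives the following rules.

\begin{enumerate}
\item A quasi-isomorphism on stalks induces a quasi-isomorphism on $|\cdot|$. A sequence that is short exact on stalks induces a triangle.
\item If $F$ is the restriction of a presheaf $G$ on $Sch$, then $|F|\simeq G(\Delta^\bullet)$. For example, the free abelian presheaf $\Z[S]$ gives the singular chain complex of $S(\C)$.
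\item $\A^1$-homotopic maps induce homotopic maps. To see this, use the path $[0,1]\subset\A^1(\C)$.
\end{enumerate}

We write $\Ztr(S)$ for the presheaf of finite correspondences to $S$, and $C_*$ for the Suslin complex.

\begin{theorem}[Voevodsky \cite{V1}, {\cite[Theorem 13.12]{MVW}}]\label{voe}
If $F$ is a presheaf with transfers with $F_{Nis}=0$, then $C_*F$ is Zariski locally acyclic. The category $DM^{eff}_{gm}(\C)$ is generated, as a thick subcategory, by the motives of smooth projective varieties. For a smooth closed subvariety $Z$ of codimension $c$ in a smooth variety $Y$, the cone of $M(Y\setminus Z)\to M(Y)$ is $M(Z)(c)[2c]$.
\end{theorem}

\begin{theorem}[Graber--Harris--Starr \cite{GHS}]\label{ghs}
A smooth projective geometrically rationally connected variety over the function field of a curve over an algebraically closed field of characteristic zero has a rational point. A complex variety fibred over a rationally connected base with rationally connected general fibre is rationally connected.
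\end{theorem}

Let $\pi:X^{an}\to X_{Zar}$ be the change of topology. The sheaves $\mathcal H^j(\Z/m)=R^j\pi_*\Z/m$ vanish for $j>d$. The norm residue theorem has the following consequence.

\begin{theorem}[\cite{SV,SV2,V2}]\label{bl}
The cycle map identifies $L^qH^n(X,\Z/m)$ with $H^n(X,\tau_{\le q}R\pi_*\Z/m)$. In particular, $L^qH^n(X,\Z/m)\to H^n(X,\Z/m)$ is bijective for $n\le q$, injective for $n=q+1$, and bijective for all $n$ when $q\ge d$.
\end{theorem}

\section{First results concerning the cycle map for one-cycles}

For a presheaf $F$ of sets or groups, put
$$F^\natural(T)=\varinjlim_W F(W),$$
where $W$ runs over the open subsets of $T\times\A^1$ that surject onto $T$. Thus, for a scheme $S$, the set $S^\natural(T)$ consists of families of rational maps from the line to $S$. For a smooth scheme $X$ we define
$$\D(X)=|\Ztr(X)^\natural|,\qquad D_k(X)=H_k\D(X).$$
The complex $\D(X)$ is functorial for finite correspondences.

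Let $K=E(z)$. Let $O\subset K$ be the Gauss valuation ring, that is, the localization of $V[z]$ at $\mathfrak m_VV[z]$. For a closed point $x$ of a $K$-scheme, let $O_x$ be the integral closure of $O$ in $K(x)$.

\begin{lemma}\label{stalk}
a) The integral closure of $O$ in a finite extension of $K$ is finite \'etale over $O$.

b) We have $S^\natural(V)=S(O)$. The group $\Ztr(S)^\natural(V)$ is free on the closed points $x$ of $S_K$ that extend to $\Spec O_x\to S$.

c) If $S$ is projective, then $\Ztr(S)^\natural(V)=Z_0(S_K)$ and $z(S,r)(V)=Z_r(S_E)$.
\end{lemma}

\begin{proof}
The value group of $O$ is divisible and its residue characteristic is zero. So every extension of the valuation is unramified and has no defect, which gives a).

The schemes $W$ occurring in the stalk have limit $\Spec O$. A finite correspondence from $W$ is determined by its generic fibre. A closed point $x$ extends to $O_x$ exactly when its closure in $S_O$ is finite over $O$. That closure is then flat, so it descends to a finite flat family over some $W$. This gives b).

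The first assertion of c) follows from the valuative criterion. For the second, the closure in $S_V$ of a subvariety of $S_E$ is flat and of finite presentation, so it descends in the same way.
\end{proof}

\begin{proposition}\label{cone}
For $X$ smooth projective, $\D(X)$ is naturally the cone of the cycle map for one-cycles. In particular there is a natural exact sequence
$$\cdots\to L_1H_k(X)\xrightarrow{cyc}H_k(X)\to D_k(X)\to L_1H_{k-1}(X)\to\cdots.$$
\end{proposition}

\begin{proof}
A relative one-cycle on $X\times\PP^1$ over $T$ is finite over an open subset of $T\times\A^1$ that surjects onto $T$. Restriction to this subset defines the second map in
$$0\to z(X,1)\otimes\Z[\PP^1]\to z(X\times\PP^1,1)\to\Ztr(X)^\natural\to0.$$
The first map is the exterior product. By Lemma \ref{stalk}, the stalk of this sequence is the exact sequence
$$0\to\bigoplus_{p\in\PP^1(E)}Z_1(X_E)\to Z_1(X_E\times\PP^1)\to Z_0(X_K)\to0.$$
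Divide the first two terms by the copy of $z(X,1)$ at $\infty$. Localization and homotopy invariance for Lawson homology show that $\D(X)$ is the cone of
$$|z(X,1)|[2]\to|z(X\times\A^1,1)|\simeq|z(X,0)|.$$
This map is the $s$-operation \cite{FG,FW3}, which for one-cycles is the cycle map.
\end{proof}

\begin{proposition}\label{bir}
If $U$ is a dense open subset of a smooth variety $Y$, then $\D(U)\to\D(Y)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
The operation $\natural$ preserves $\A^1$-homotopies. Hence $\D$ is homotopy invariant, and $|F^\natural|\simeq|(C_*F)^\natural|$ for every $F$.

Suppose that $F$ has transfers and $F_{Nis}=0$. By Theorem \ref{voe}, the homology presheaves $H$ of $C_*F$ vanish Zariski locally. Since $O$ is local, $H^\natural$ has zero stalks. Thus $|F^\natural|\simeq0$. Applied to
$$F=\Ztr(U_1\cup U_2)/(\Ztr(U_1)+\Ztr(U_2)),$$
this gives the Mayer--Vietoris property for $\D$. So $\D$ extends to a triangulated functor on $DM^{eff}_{gm}(\C)$.

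Let $Z$ be smooth projective. The projective bundle formulas \cite{FG} show that the kernels of push-forward from $Z\times\PP^1$ to $Z$, on $L_1H_k$ and on $H_k$, are $L_0H_{k-2}(Z)$ and $H_{k-2}(Z)$. The cycle map identifies these two groups. Hence $\D(Z\times\PP^1)\simeq\D(Z)$, and $\D$ kills $M(Z)(1)$. By Theorem \ref{voe}, it kills $M(1)$ for every effective geometric motive $M$. Now stratify $Y\setminus U$ by smooth subvarieties and apply the Gysin triangles.
\end{proof}

\section{Families of rational maps}

In this section $X\subset\PP^n$ is smooth, projective and rationally connected, of dimension $d>0$. We denote its affine cone by $\mathcal C\subset\C^{n+1}$ and fix a Riemannian metric on $X$. Parameter spaces $T$ are compact polyhedra.

A \emph{family} is a map $g:T\times\PP^1\to X$ such that each $g_t$ is continuous. We call $g$ \emph{meromorphic} near a point if, on a neighbourhood $T'\times D$ with $D$ a disc, there is a continuous map $s$ to $\mathcal C$ with these properties: each $s_t$ is holomorphic and not identically zero, and $g=[s]$ wherever $s\ne0$. Such an $s$ is a \emph{representative}.

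A family is \emph{rational} if it is meromorphic near every point. It is \emph{mixed} if near every point it is meromorphic or continuous. For example, $g_t(z)=t/z$ with $t\in[0,1]$ is a rational family of maps to $\PP^1$, although its degree drops at $t=0$. For a mixed family, the set $\Sigma(g)$ of points near which $g$ is not continuous is closed, and has finite fibres over $T$. Homotopies are families over $T\times[0,1]$. We take them stationary near the ends, so that they can be concatenated.

Near any $t_0\in T$, a rational family has a representative given by binary forms of a fixed degree with continuous coefficients. Indeed, choose a linear form $\ell$ that does not vanish identically on $g_{t_0}$. Weierstrass preparation, applied to $\ell(s)$ for the local representatives, gives a continuous family of common denominators for the functions $s_j/\ell(s)$. If $g$ is continuous near $(t_0,\infty)$, we can choose this representative to be nonzero at $\infty$.

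\begin{theorem}\label{contr}
Let $U\subset X$ be a dense Zariski open subset. Every rational family with no member contained in $X\setminus U$ is homotopic, through such families, to a constant family.
\end{theorem}

The proof rests on two propositions. The first replaces mixed families by rational ones, and the second contracts mixed families.

\begin{proposition}\label{repl}
Let $g$ be a mixed family over $T$ that is rational over a neighbourhood of a closed set $T_0$. Let $P\subset\PP^1$ be finite and let $\delta>0$. There is a mixed homotopy $G$ from $g$ to a rational family, stationary over $T_0$, with the following property. If $p\in P$ and $g$ is continuous near $(t,p)$, then $G$ is continuous near $\{t\}\times[0,1]\times\{p\}$, and its values on this segment are within $\delta$ of $g(t,p)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Charts swept out by rational curves.}
For each $x\in X$ there is $u:\PP^1\to X$ with $u(0)=x$ and $u^*T_X$ ample \cite[IV.3.9]{Ko}. After composing with a double cover, we may assume that all summands of $u^*T_X$ have degree at least two. The map sending a deformation of $u$ to its $1$-jet at $0$ is then a submersion. So, for every $v$ in a nonempty open subset of $T_xX$, there are a ball $\mathbb B\subset\C^{d-1}$ and a holomorphic map $\varphi:\mathbb B\times\PP^1\to X$ that is a chart near $(0,0)$ and satisfies $\varphi(0,0)=x$ and $\partial_\lambda\varphi(0,0)=v$. Here $\lambda$ is the affine coordinate on $\PP^1$. After shrinking $\mathbb B$, the map $\varphi$ is given by binary forms with coefficients holomorphic on $\mathbb B$.

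By compactness we obtain finitely many such maps $\varphi_1,\dots,\varphi_I$, with charts $\Omega_i\subset X$ and vector fields $v_i=\partial/\partial\lambda$ on $\Omega_i$. Using dual bases and a partition of unity, we also obtain continuous $(1,0)$-forms $\alpha_i$, compactly supported in $\Omega_i$, such that
\begin{equation}\label{span}
v=\sum_i\alpha_i(v)v_i\qquad\text{for all }v\in T^{1,0}X.
\end{equation}

\emph{Step 2. Perturbations of $g$.}
Embed $X$ smoothly in a Euclidean space. Mollify $g$ in the variable $z$, cut off the change near $\Sigma(g)$ and $T_0\times\PP^1$, and retract to $X$. The cut-off can be made inside the open set where $g$ is meromorphic. This is an arbitrarily small mixed homotopy. So we may assume that, off $\Sigma(g)$, the map $g$ is $C^1$ in $z$ with derivatives continuous in $(t,z)$.

Cover $\Sigma(g)$ by the interiors of finitely many compact sets, each lying in the domain of a representative. Add to $\Sigma(g)$ the zeros of these representatives in these sets. The result is a closed set $\Sigma$ with finite fibres. Near each point of $\Sigma$, the family has a representative whose zeros all lie in $\Sigma$. At a point outside $\Sigma(g)$, take a representative without zeros.

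For large $k$ there are holomorphic vector fields $w_1,\dots,w_M$ on $\mathcal C\setminus0$ that span every tangent space and satisfy $w_j(cs)=c^{k+1}w_j(s)$. They are generating sections of the $k$-th twist of the vector bundle $T(\mathcal C\setminus0)/\C^*$ on $X$. If $\eta\in\C^M$ and $|\eta||s|^k$ is small, the flow of $\sum\eta_jw_j$ starting at $s$ exists for time one. Its endpoint $s'$ satisfies
\begin{equation}\label{size}
\tfrac12|s|\le|s'|\le2|s|.
\end{equation}
Replacing $(s,\eta)$ by $(cs,c^{-k}\eta)$ replaces $s'$ by $cs'$. Hence
$$\Exp([s],\eta\otimes s^{\otimes k})=[s']$$
defines a holomorphic map to $X$ from a neighbourhood of the zero section of $\mathcal O_X(-k)^M$. Its derivative along each fibre is surjective at zero.

Choose continuous maps $b_1,\dots,b_L:T\times\PP^1\to(\C^{n+1})^{\otimes k}$ such that:
\begin{itemize}
\item $b_l(t,z)$ lies in the $k$-th tensor power of the line $g(t,z)$;
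\item $b_l$ is $C^1$ in $z$, with continuous derivatives, and holomorphic in $z$ near $\Sigma$;
\item the $b_l$ have no common zero outside $\Sigma$.
\end{itemize}
To construct them near a point of $\Sigma$, take $\rho(t)\chi(z)s^{\otimes k}$. Here $s$ is a representative with zeros in $\Sigma$, and $\rho,\chi$ are cut-off functions, with $\chi$ locally constant near $\Sigma_t$ for $t$ in the support of $\rho$. Finitely many of these have no common zero, outside $\Sigma$, on a neighbourhood of $\Sigma$. Complete the collection with sections supported away from $\Sigma$.

For small $\xi=(\xi_l)\in(\C^M)^L=\C^N$, put
$$\Psi(t,z,\xi)=\Exp\Big(g(t,z),\sum_l\xi_l\otimes b_l(t,z)\Big).$$
This is holomorphic in $\xi$ and equals $g$ at $\xi=0$. Off $\Sigma$, its $\xi$-derivative $D\Psi$ is surjective at $\xi=0$. The form $\db_z\Psi$ is holomorphic in $\xi$ and vanishes on a fixed neighbourhood of $\Sigma$.

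Suppose that $\xi(t,z)$ is small, continuous, and holomorphic in $z$ near $\Sigma$. Then $\Psi(t,z,\xi(t,z))$ is a mixed family, meromorphic near $\Sigma$, and continuous wherever $g$ is. Indeed, near $\Sigma$ the flow carries a representative $s$ to a map $s'$ that is continuous and holomorphic in $z$ where $s\neq0$. By \eqref{size}, extension by zero makes $s'$ a representative.

\emph{Step 3. An equation with surjective linearization.}
Off $\Sigma$, let $R$ be the inverse of the restriction of $D\Psi$ to the orthogonal complement of $\ker D\Psi|_{\xi=0}$. It is a right inverse of $D\Psi$, holomorphic in $\xi$. Over any compact set disjoint from $\Sigma$, it is defined for uniformly small $\xi$.

Let $\omega_1,\dots,\omega_r$ be continuous $\C^N$-valued fibrewise $(0,1)$-forms on $T\times\PP^1$, with supports disjoint from $\Sigma$. They will be chosen below. For $a\in\C^r$, write $\omega(a)=\sum a_j\omega_j$ and define
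\begin{align*}
\mu_i(a)&=\alpha_i\big(\db g+D\Psi|_{\xi=0}\,\omega(a)\big),\\
F_t(\xi,a)&=R\Big(\sum_i\mu_i(a)v_i(\Psi)-\db_z\Psi\Big)+(1-R\,D\Psi)\,\omega(a).
\end{align*}
We set $F=0$ near $\Sigma$, where all the forms involved vanish. The $\mu_i(a)$ are supported in a fixed compact set that avoids $\Sigma$ and is mapped into $\Omega_i$ by $g$. For small $\xi$, the expression $Rv_i(\Psi)$ is defined on a fixed neighbourhood of this set.

By \eqref{span}, $F_t(0,0)=0$, and the derivative of $F_t$ at $(0,0)$ has the form
$$F_t'(\xi,a)=B_t\xi+\omega(a).$$
Here $B$ is a continuous matrix of $(0,1)$-forms that does not depend on the $\omega_j$. The operators
$$\db-B_t:W^{1,4}(\PP^1,\C^N)\to L^4(\PP^1,\Lambda^{0,1}\otimes\C^N)$$
are Fredholm and norm-continuous in $t$. Smooth forms supported away from the finite set $\Sigma_t$ are dense in $L^4$, so finitely many of them span the cokernel. By compactness of $T$ and cut-offs in $t$, we can choose the $\omega_j$ so that
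$$(\xi,a)\mapsto\db\xi-F'_t(\xi,a)$$
is surjective for every $t$. Choose a norm-continuous family $Q_t$ of right inverses. Each $Q_t$ is compact as a map from $L^4$ to the Banach space
$$\mathcal B=C^{0,1/4}(\PP^1,\C^N)\times\C^r.$$

\emph{Step 4. Concentration on discs.}
Write $\mu_i(a)=c_i(t,z,a)\,d\bar z$. For each $m$ we choose finitely many disjoint closed discs $\Delta=\{|z-p_\Delta|\le r_\Delta\}$ in $\C\setminus P$, and give each a label $i(\Delta)\in\{1,\dots,I\}$. Put
$$\mu_i^m(a)=I\sum_{i(\Delta)=i}c_i(t,p_\Delta,a)\,1_\Delta\,d\bar z.$$
We arrange that the radii tend to zero, that the $\mu_i^m(a)$ are uniformly bounded, and that they converge weakly in $L^4$ to $\mu_i(a)$, uniformly for $t\in T$ and $|a|\le1$. To do so, cut a large square into very small squares, and each small square into $I$ strips of equal area. Then fill all but a small proportion of the $i$-th strip with discs labelled $i$.

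Let $F_t^m$ be obtained from $F_t$ by replacing $\mu_i$ with $\mu_i^m$. For large $m$ it is defined on a fixed ball about $0$ in $\mathcal B$, and it vanishes on a fixed neighbourhood of $\Sigma$. On this ball consider the holomorphic maps
$$\Phi_t^m(y)=Q_t\big(F_t^m(y)-F_t'y\big),\qquad y=(\xi,a).$$
We claim that $Q_t(F_t^m(y)-F_t(y))\to0$ in $\mathcal B$, uniformly in $t$ and $y$. Take sequences $t_m$ and $y_m$. After passing to a subsequence, $t_m$ converges and $y_m$ converges uniformly, by Arzel\`a--Ascoli. Then $F_{t_m}^m(y_m)-F_{t_m}(y_m)$ tends weakly to zero. Compactness and norm-continuity of $Q_t$ prove the claim.

It follows that $\|\Phi_t^m(y)\|\le C\|y\|^2+o(1)$. Choose $\epsilon$ small and then $m$ large, so that $\|\Phi_t^m(y)\|\le\epsilon/2$ for $\|y\|<3\epsilon$. By the Cauchy estimates, $\Phi_t^m$ is a contraction of the closed $\epsilon$-ball, uniformly in $t$. Its fixed point $(\xi_t,a_t)$ is continuous in $t$. It satisfies $\xi_t\in W^{1,4}$ and $\db\xi_t=F_t^m(\xi_t,a_t)$.

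In particular, $\xi$ is holomorphic near $\Sigma$. So $\Psi(t,z,\tau\xi_t(z))$, for $0\le\tau\le1$, is a mixed homotopy from $g$ to a family $\gamma$. The chain rule gives
\begin{equation}\label{eqn}
\db\gamma_t=\sum_i\mu_i^m(a_t)\,v_i(\gamma_t).
\end{equation}
If $t\in T_0$, then $\db g_t=0$ and $F_t^m(0)=0$. In that case the fixed point is zero, and so is the right side of \eqref{eqn}.

\emph{Step 5. Insertion of poles.}
Fix a disc $\Delta$ with label $i$, centre $p$ and radius $r$. On $\Delta$, equation \eqref{eqn} reads $\db\gamma_t=c(t)v_i(\gamma_t)\,d\bar z$, with $c$ continuous. For $t$ near the support of $c$, the map $\gamma$ is continuous on $\Delta$ and takes it into $\Omega_i$. For such $t$ we can write
$$\gamma_t=\varphi_i\big(y_t(z),\ \lambda_t(z)+c(t)(\bar z-\bar p)\big),$$
with $y_t$ and $\lambda_t$ holomorphic inside $\Delta$. Replace this by
$$h_t=\varphi_i\Big(y_t(z),\ \lambda_t(z)+\frac{c(t)r^2}{z-p}\Big).$$
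The two formulas agree on $\partial\Delta$, and also when $c(t)=0$. Make this replacement in every disc.

Near $\partial\Delta$, the resulting map $h_t$ lies in $W^{1,4}$ and satisfies $\db h_t=0$ almost everywhere, so it is holomorphic. Near $p$, substitute the pair $\big(z-p,\ (z-p)\lambda_t+c(t)r^2\big)$ into the binary forms defining $\varphi_i$. This gives a representative, including at parameters where $c$ vanishes. Thus $h$ is a rational family.

To join $\gamma$ to $h$, first deform $\bar z-\bar p$, relative to $\partial\Delta$, to a continuous function vanishing near $p$. Then interpolate linearly between this function and $r^2/(z-p)$. The same substitution shows that this is a mixed homotopy. It changes nothing near $P$ or over $T_0$. Taking $\epsilon$ and the initial smoothing small gives the required bound by $\delta$.
\end{proof}

\begin{proposition}\label{mixed}
Fix $x_0\in X$. Every mixed family is homotopic, through mixed families, to the constant family $x_0$.
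\end{proposition}

\begin{proof}
\emph{Step 1. Families supported in a disc.}
Suppose that $g=x_0$ outside a compact subset of the unit disc. We show that $g$ can be contracted through families with this property.

Apply Proposition \ref{repl} with $P=\{\infty\}$ and small $\delta$, and let $h$ be the resulting rational family. Locally on $T$, it has a polynomial representative $s_t$ of degree exactly $e$. The polynomials $\varepsilon^es_t(z/\varepsilon)$ show that $h_t(z/\varepsilon)$ extends to a rational family over $0\le\varepsilon\le1$. At $\varepsilon=0$ it is the constant map $h_t(\infty)$. Move this constant to $x_0$ in a coordinate ball centred at $x_0$.

The whole contraction is continuous for large $|z|$, with values in this ball. Multiply it there by a cut-off function vanishing near $\infty$. We obtain a contraction $H$ of $g$ that equals $x_0$ outside a large disc. For large $M$, first deform $g(z)$ to $g(Mz)$ and then apply $H(Mz)$. This contraction is supported in the unit disc.

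\emph{Step 2. Making $g$ constant along circles.}
Let $g$ be arbitrary, and let $\varepsilon$ be small compared with the injectivity radius of $X$. For each $t$ there is a great circle of $\PP^1$ missing $\Sigma(g)_t$. By compactness there are closed sets $T_i$ whose interiors cover $T$, points $t_i\in T_i$, and great circles $\Gamma_i$, such that $g$ is continuous near $T_i\times\Gamma_i$ and
$$\operatorname{dist}(g(t,z),g(t_i,z))<\varepsilon\qquad\text{on }T_i\times\Gamma_i.$$
After a small perturbation, the circles are distinct and no three have a common point.

Put $Z=\bigcup_iT_i\times\Gamma_i$. Form a graph $\widehat\Gamma$ from $\coprod\Gamma_i$ by identifying the crossing points of $\Gamma_i$ and $\Gamma_j$ whenever $T_i\cap T_j\ne\emptyset$. There is a continuous projection $Z\to\widehat\Gamma$. At each identified point, the maps $g_{t_i}|_{\Gamma_i}$ disagree by less than $2\varepsilon$. Correct them near these points along short geodesics to obtain a map $\widehat\Gamma\to X$. Its pull-back to $Z$ is within $4\varepsilon$ of $g|_Z$, and so is homotopic to it.

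Since $X$ is rationally connected, it is simply connected. Hence $g|_Z$ is null-homotopic. The null-homotopy extends to a neighbourhood of $Z$ disjoint from $\Sigma(g)$. Cutting off its time parameter, we may assume that $g=x_0$ near $Z$.

\emph{Step 3. Induction over simplices.}
For a nonempty set $S$ of indices, let $\mathcal F_S$ be the class of mixed families equal to $x_0$ near $\bigcup_{i\in S}\Gamma_i$. This union is connected, so its complementary components are conformally discs. By Step 1, every family in $\mathcal F_S$ can be contracted within $\mathcal F_S$. Consequently, a family in $\mathcal F_S$ given near a closed subset of a parameter space extends, after shrinking the neighbourhood, to the whole space. One uses a contraction whose time parameter rises from $0$ to $1$ away from the closed subset.

Triangulate $T$ so finely that
$$S(\sigma)=\{i:\sigma\subset\operatorname{int}T_i\}$$
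is nonempty for every closed simplex $\sigma$. Near $\sigma$, both $g$ and $x_0$ belong to $\mathcal F_{S(\sigma)}$. If $\tau$ is a face of $\sigma$, then $\mathcal F_{S(\tau)}\subset\mathcal F_{S(\sigma)}$. Start with $g$ near $T\times\{0\}$ and $x_0$ near $T\times\{1\}$. By induction on $\dim\sigma$, extend from a neighbourhood of $\partial(\sigma\times[0,1])$ to a neighbourhood of $\sigma\times[0,1]$, within $\mathcal F_{S(\sigma)}$. This produces the required homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contr}]
Choose $x_0\in U$ and a mixed contraction $G$ of the given family, over $T'=T\times[0,1]$. Call $p\in\PP^1$ \emph{good} for $u\in T'$ if $G$ is continuous near $(u,p)$ and $G(u,p)\in U$. This is an open condition on $u$. Some finite set $P_1$ contains a good point for every $u$ in a closed neighbourhood of the two ends.

Cover the rest of $T'$ by finitely many small open sets $N_l$ whose closures avoid the ends. Choose disjoint closed discs $\Delta_l$ avoiding $P_1$, such that $G$ is continuous near $\overline N_l\times\Delta_l$ and maps this set into a coordinate ball. Interpolating in these balls, we can make the centre of $\Delta_l$ good on a smaller set $N_l'$, where the $N_l'$ still cover the rest of $T'$. The family remains mixed and is unchanged near the ends.

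Let $P$ be the union of $P_1$ and these centres. By compactness there is $\delta>0$ such that every $u$ has a good point $p\in P$ with $\operatorname{dist}(G(u,p),X\setminus U)>\delta$. Apply Proposition \ref{repl} to $G$, relative to the ends. The result is a rational contraction with no member contained in $X\setminus U$.
\end{proof}

\begin{corollary}\label{acyc}
If $U$ is a smooth rationally connected variety, then the augmentation $|\Z[U^\natural]|\to\Z$ is a quasi-isomorphism.
\end{corollary}

\begin{proof}
We may assume that $\dim U>0$. Let $X$ be a smooth projective compactification. The presheaf $U^\natural$ is defined on all of $Sch$. We first identify $U^\natural(\Delta^j)$ with the set of rational families over $\Delta^j$ that have no member in $X\setminus U$.

An element of $U^\natural(S)$ has polynomial representatives locally on $S$, so it gives such a family. Two elements giving the same family agree in the colimit, because the locus in $S\times S'$ where their rational maps agree is Zariski closed. Conversely, let a rational family have local polynomial representatives $s^{(l)}$, and let $\rho_l$ be a subordinate partition of unity. If $M$ exceeds all the degrees, then $\sum_l\rho_lz^{lM}s^{(l)}$ is a global representative. It defines a continuous map from $\Delta^j$ to the reduced scheme of polynomial maps of bounded degree to $\mathcal C$ that generically lie over $U$. This scheme carries a universal element of $U^\natural$.

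A homology class of $U^\natural(\Delta^\bullet)$ is represented on a finite $\Delta$-complex $T$, with compatible rational families on its simplices. Replace the barycentric coordinates $x_i$ by the normalization of $\max(x_i-\varepsilon,0)$. This changes the data by a simplexwise homotopy, after which they are locally pulled back from a single simplex. They therefore form a rational family over $T$. Its contraction, given by Theorem \ref{contr}, shows that the class comes from a point.
\end{proof}

\section{Comparing Lawson homology with singular homology}

Let $X$ be smooth, projective and rationally connected, of positive dimension. To prove Theorem \ref{A} we extend Corollary \ref{acyc} to the symmetric powers of $X$ and then take the group completion.

Call a scheme $Z$ \emph{$\natural$-acyclic} if $|\Z[Z^\natural]|\to\Z$ is a quasi-isomorphism. For $Z'\subset Z$ closed, put
$$Q(Z,Z')=\Z[Z^\natural]/\Z[Z'^\natural].$$
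Its stalk is free on the $O$-points of $Z$ whose generic point lies outside $Z'$. The valuative criterion gives the following excision property. If $\nu:Z_1\to Z$ is finite and is an isomorphism over $Z\setminus Z'$, then $Q(Z_1,\nu^{-1}Z')\to Q(Z,Z')$ is an isomorphism on stalks.

For a partition $\alpha$ of $\{1,\dots,N\}$, let $X_\alpha\subset X^N$ be the corresponding partial diagonal. Let $\partial X_\alpha$ be the union of the partial diagonals strictly contained in it. This union is nonempty unless $X_\alpha$ is the small diagonal.

\begin{proposition}\label{quot}
Let a finite group $\Gamma$ act on $\{1,\dots,N\}$, and let $Z\subset X^N$ be a nonempty $\Gamma$-stable union of partial diagonals.

a) If $A$ is a dense open subset of a representation of $\Gamma$, stable under $\Gamma$ and with free action, then $(Z\times A)/\Gamma$ is $\natural$-acyclic.

b) The quotient $Z/\Gamma$ is $\natural$-acyclic.
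\end{proposition}

\begin{proof}
In both parts we use induction on the number of partial diagonals contained in $Z$, for all groups at once. If $Z$ is the small diagonal, both quotients are smooth and rationally connected, and Corollary \ref{acyc} applies.

Otherwise choose a maximal $X_\alpha\subset Z$, with stabilizer $\Gamma_\alpha$. Let $Z'$ be the union of the partial diagonals in $Z$ that are not conjugate to $X_\alpha$. Then $Z'$ is nonempty, and $Z\setminus Z'$ is the disjoint union of the conjugates of $X_\alpha\setminus\partial X_\alpha$.

For a), excision identifies the stalks of
$$Q\big((Z\times A)/\Gamma,(Z'\times A)/\Gamma\big)\quad\text{and}\quad Q\big((X_\alpha\times A)/\Gamma_\alpha,(\partial X_\alpha\times A)/\Gamma_\alpha\big).$$
The variety $(X_\alpha\times A)/\Gamma_\alpha$ is smooth and rationally connected, so it is $\natural$-acyclic. The quotients formed from $\partial X_\alpha$ and from $Z'$ are $\natural$-acyclic by induction. This proves a).

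For b), the same excision reduces us to proving
$$|Q(X^m/G,Y/G)|\simeq0.$$
Here $m\ge2$ is the number of blocks of $\alpha$, the group $G\subset S_m$ is the image of $\Gamma_\alpha$, and $Y\subset X^m$ is the union of the proper partial diagonals. The action of $G$ on $X^m\setminus Y$ is free. Let $A\subset\A^m$ be the set of points with distinct coordinates, and put
$$Q_j=Q\big((X^m\times A^{j+1})/G,\ (Y\times A^{j+1})/G\big).$$
By a), $|Q_j|\simeq0$. It suffices to show that the augmented complex $Q_\bullet\to Q(X^m/G,Y/G)$ is exact on stalks.

Let $x$ be an $O$-point of $X^m/G$ with generic point outside $Y/G$. It determines a $G$-torsor over $K$. By Lemma \ref{stalk}(a), the normalization of $O$ in this torsor is a $G$-torsor $\tau$ over $O$. The equivariant map to $X^m$ extends to $\tau$, since $X^m\to X^m/G$ is finite. Let $S_x$ be the set of equivariant maps $\tau\to A$. The $O$-points of $(X^m\times A^{j+1})/G$ above $x$ are then exactly the elements of $S_x^{j+1}$.

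By descent, the equivariant maps $\tau\to\A^m$ are the $O$-points of an affine $m$-space over $O$. Landing in $A$ is an open condition, nonempty on the closed fibre. The residue field of $O$ is infinite, so $S_x\neq\emptyset$. The stalk of the augmented complex is the direct sum over $x$ of the exact complexes $\Z[S_x^{\bullet+1}]\to\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put
$$\mathcal M=\coprod_{N\ge0}(\Sym^NX)^\natural,\qquad\mathcal A=\Ztr(X)^\natural.$$
A map from a smooth variety to $\Sym^NX$ defines an effective finite correspondence \cite{SV}, so there is a homomorphism $\mathcal M\to\mathcal A$. By Lemma \ref{stalk}, its stalk is the inclusion of the effective zero-cycles in $Z_0(X_K)$. This is the inclusion of a free commutative monoid in its group completion. Hence the map of bar complexes $\Z[B_\bullet\mathcal M]\to\Z[B_\bullet\mathcal A]$ is a quasi-isomorphism on stalks.

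Products of symmetric powers of $X$ are $\natural$-acyclic by Proposition \ref{quot}(b). The degree therefore gives $|\Z[\mathcal M^j]|\simeq\Z[\mathbb N^j]$ for every $j$. It follows that
$$|\Z[B_\bullet\mathcal A]|\simeq\Z[B_\bullet\mathbb N].$$
So the connected simplicial abelian group $B(\mathcal A_h(\Delta^\bullet))$ has the homology of a circle. Its fundamental group is its first homology group, and its higher homotopy groups inject into its homology. Thus
\begin{equation}\label{point}
D_0(X)=\Z,\qquad D_k(X)=0\quad(k>0).
\end{equation}
Proposition \ref{cone} now proves the theorem.
\end{proof}

By Proposition \ref{bir}, formula \eqref{point} holds for every smooth rationally connected variety, projective or not.

\section{The case of rationally connected fibrations}

We deduce Theorem \ref{B} from \eqref{point}, first when there is a section and then by descent. In the next two propositions, $f:Y\to U$ is a smooth projective morphism of smooth varieties with rationally connected fibres.

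\begin{proposition}\label{section}
If $f$ has a section $\sigma$, then $\D(Y)\to\D(U)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
By Proposition \ref{bir} we may shrink $U$. So assume that $U$ is finite \'etale over a dense open subset $U_0$ of an affine space. Let $Y'\to U_0$ be the Weil restriction of $Y$. A point of $Y'$ above $u_0$ is a tuple $(y_u)$, with $y_u\in Y_u$ for each $u\in U$ above $u_0$. The morphism $Y'\to U_0$ is smooth and projective with rationally connected fibres. By Theorem \ref{ghs}, the variety $Y'$ is rationally connected.

Define $\iota:Y\to Y'$ by sending $y\in Y_u$ to the tuple with entry $y$ at $u$ and entry $\sigma(u')$ at each $u'\ne u$. This is a morphism, because the diagonal of $U\times_{U_0}U$ is open and closed. Let $p$ be the finite correspondence $(y_u)\mapsto\sum_u[y_u]$ from $Y'$ to $Y$. Then
$$p\circ\iota=\mathrm{id}_Y+\sigma\circ c\circ f,$$
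where $c$ is the correspondence from $U$ to itself given by the complement of the diagonal in $U\times_{U_0}U$.

For $k>0$ we have $D_k(Y')=0$, so $\mathrm{id}=-\sigma_*c_*f_*$ on $D_k(Y)$. Hence $f_*$ is injective, and the section makes it surjective. In degree zero, Propositions \ref{cone} and \ref{bir} identify both groups with $\Z$ through the map to a point.
\end{proof}

\begin{proposition}\label{descent}
The conclusion of Proposition \ref{section} holds without a section.
\end{proposition}

\begin{proof}
Let $Y_j$ be the $(j+1)$-fold fibre product of $Y$ over $U$. Every face map $Y_{j+1}\to Y_j$ is smooth and projective, has rationally connected fibres, and has a section. By Proposition \ref{section}, all face maps induce quasi-isomorphisms on $\D$. So $\D(Y)$ is quasi-isomorphic to the total complex of $\D(Y_\bullet)$.

It remains to show that $\Ztr(Y_\bullet)^\natural\to\Ztr(U)^\natural$ is a resolution on stalks. Since $Y_j\to U$ is proper, a closed point $x$ of $(Y_j)_K$ extends to $O_x$ if and only if its image $u$ extends to $O_u$. By Lemma \ref{stalk}, the stalk of the augmented complex is thus the direct sum, over these points $u$, of the complexes
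$$\cdots\to Z_0(Y_u\times_{K(u)}Y_u)\to Z_0(Y_u)\to\Z\to0.$$
The field $K(u)$ is the function field of a curve over $E$. By Theorem \ref{ghs}, $Y_u$ has a $K(u)$-point. Taking the product with this point gives a contracting homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{bir} we may resolve the indeterminacy of $f$, and then restrict to a dense open subset of $B$ over which $f$ is smooth with rationally connected fibres. Proposition \ref{descent} gives $\D(X)\simeq\D(B)$. By Proposition \ref{cone}, these complexes are the two cones. If $f$ is a morphism, it induces a map between the long exact sequences of Proposition \ref{cone} that is bijective on every third term. This yields the stated exact sequence.
\end{proof}

\begin{corollary}\label{mrc}
Let $X$ be smooth projective of dimension $d\geq1$, and let $b$ be the dimension of its maximal rationally connected quotient.

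a) The map $L_1H_k(X,\Z/m)\to H_k(X,\Z/m)$ is bijective for $k>b$ and injective for $k=b$.

b) The Kato homology group $H^{d-k}(X,\mathcal H^d(\Z/m))$ vanishes for $k>b$. In particular, $H^d_{nr}(X,\Z/m)=0$ if $X$ is uniruled.

c) If $b\le2$, then the integral map $cyc_{1,k}$ is bijective for $k\ge3$ and injective for $k=2$.
\end{corollary}

\begin{proof}
Let $B$ be a smooth projective model of the quotient. The complex $\D(B)\otimes^L\Z/m$ has no homology above degree $b$. This is clear for $b=0$, and otherwise follows from Theorem \ref{bl} with $q=b-1$. Theorem \ref{B} then gives a).

By Theorem \ref{bl} with $q=d-1$, the group in b) is an extension of the kernel of the mod $m$ cycle map in degree $k-1$ by its cokernel in degree $k$. So b) follows from a).

If $b\le2$, then $D_k(B)=0$ for $k\ge3$. This is immediate for $b\le1$. For a surface it is Friedlander's computation of the Lawson homology of divisors \cite{F}. This proves c).
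\end{proof}

\section{Semi-topological K-theory of uniruled varieties}

For $\Lambda=\Z$ or $\Z/m$, the maps $\kappa_i$ are the abutment of a morphism of spectral sequences \cite{FHW}. On the $E_2$-terms of total degree $i$, this morphism consists of the cycle maps
\begin{equation}\label{E2}
L^qH^{2q-i}(X,\Lambda)\to H^{2q-i}(X,\Lambda),\qquad q\ge0.
\end{equation}
The target is the Atiyah--Hirzebruch spectral sequence. Differentials lower $i$ by one, and the filtrations are finite.

Say that a map of graded groups \emph{satisfies $I_n$} if it is bijective in degrees $\ge n$ and injective in degree $n-1$. Let $\mathbf C$ be the cofibre of the map of spectra inducing $\kappa$. Then $\kappa$ satisfies $I_n$ if and only if $\pi_j\mathbf C=0$ for all $j\ge n$. The same holds with coefficients.

\begin{lemma}\label{ss}
If \eqref{E2} satisfies $I_n$, then so does $\kappa$ with coefficients $\Lambda$. If moreover $\kappa_{n-1}$ is surjective, then every topological permanent cycle of total degree $n-1$ lies in the image of \eqref{E2}.
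\end{lemma}

\begin{proof}
Suppose that $I_n$ holds on a page. Then cycles correspond bijectively in degrees $\ge n$, and boundaries correspond bijectively in degrees $\ge n-1$. So $I_n$ holds on the next page. It therefore holds on $E_\infty$ and on the abutments.

A surjection of finitely filtered groups that is injective on the graded pieces is bijective on them. So, under the second hypothesis, every permanent cycle of degree $n-1$ lies in the image modulo boundaries. These boundaries lie in the image as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $\Lambda=\Z/m$. By Theorem \ref{bl}, the map \eqref{E2} satisfies $I_{d-2}$ for $q\le d-2$ and for $q\ge d$. For $q=d-1$ it is the cycle map on $L_1H_{i+2}(X,\Z/m)$. Since $X$ is uniruled, we have $b\le d-1$, and Corollary \ref{mrc}(a) gives $I_{d-2}$ in this weight too. Lemma \ref{ss} proves a).

Consequently $\pi_j(\mathbf C/m)=0$ for $j\ge d-2$ and all $m$. So $\pi_j\mathbf C$ is torsion free for $j\ge d-3$. The hypothesis of b) says that these groups are torsion. They therefore vanish.
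\end{proof}

\begin{proof}[Proof of Theorem \ref{Dthm}]
By \cite[Theorem 1.2]{Vo}, the map $\kappa\otimes\Q$ satisfies $I_1$. If $X$ is uniruled, Theorem \ref{C}(b) gives $I_1$ integrally.

For an arbitrary fourfold, Theorem \ref{bl} shows that \eqref{E2} satisfies $I_3$ with finite coefficients. So $\pi_j\mathbf C$ is torsion free for $j\ge2$. Under our hypothesis on zero-cycles these groups are also torsion, and $\kappa$ satisfies $I_2$.

For the example, let $S$ be an Enriques surface. Let $\alpha\in H^2(S,\Z/2)$ lift the nonzero Brauer class, so that $\alpha$ is nonzero at the generic point. We use a result of Gabber, in the form given in \cite{CT}: if a mod $2$ cohomology class on a smooth projective variety is nonzero at the generic point, then so is its exterior product with some $\beta\in H^1(E_1,\Z/2)$, for a suitable elliptic curve $E_1$. Applying this twice gives
$$X=S\times E_1\times E_2,\qquad\theta=\alpha\times\beta_1\times\beta_2\in H^4(X,\Z/2),$$
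with $\theta$ nonzero at the generic point. Since $CH_0(S)=\Z$ \cite{BKL}, the zero-cycles of $X$ are supported on a copy of $E_1\times E_2$.

Regard $\theta$ as an element of the topological $E_2$-term with $q=3$ and $i=2$. It is a permanent cycle. Indeed, $E_1\times E_2$ is stably a wedge of spheres, and the differentials on $\alpha$ take values in $H^{\ge5}(S,\Z/2)=0$. On the other hand, Theorem \ref{bl} shows that every class coming from $L^3H^4(X,\Z/2)$ vanishes at the generic point. By Lemma \ref{ss}, $\kappa_2$ is not surjective with coefficients $\Z/2$.

Integrally, $\kappa_2$ is bijective and $\kappa_1$ is injective. If $\kappa_1$ were surjective, the coefficient sequence would make $\kappa_2$ bijective with coefficients $\Z/2$. Hence $\kappa_1$ is not surjective.
\end{proof}

\begin{remark}
For $d\ge4$, the range in Theorem \ref{C}(b) cannot be lowered, even for rational varieties. Let $X$ be the blow-up of $\PP^d$ along a smooth complete intersection of codimension two and large degree. Then $h^{d-1,1}(X)\ne0$. The image of $L^{d-2}H^d(X)$ has coniveau at least two, so it does not span $H^d(X,\Q)$. The Chern character isomorphism of \cite{FW2} then shows that $\kappa_{d-4}\otimes\Q$ is not surjective.
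\end{remark}

\end{document}
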